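\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[mathscr]{euscript}

\newtheorem{thmInt}{Theorem}
\renewcommand{\thethmInt}{\Alph{thmInt}}
\newtheorem{corInt}[thmInt]{Corollary}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{reminder}[prop]{Reminder}
\newtheorem{construction}[prop]{Construction}
\numberwithin{equation}{section}

\newcommand{\ca}{\mathscr A}\newcommand{\cb}{\mathscr B}
\newcommand{\cd}{\mathscr D}\newcommand{\ce}{\mathscr E}
\newcommand{\cf}{\mathscr F}\newcommand{\cs}{\mathscr S}
\newcommand{\ct}{\mathscr T}\newcommand{\cz}{\mathscr Z}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}\newcommand{\Sph}{\mathbb S}
\newcommand{\Sp}{\mathbf{Sp}}\newcommand{\HH}{\mathbf H}
\newcommand{\fF}{\mathsf F}\newcommand{\fG}{\mathsf G}
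\newcommand{\Ho}{\mathrm{Ho}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\Ph}{\mathrm{Ph}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\Msb}{M^{\mathrm{sb}}}\newcommand{\Mct}{M^{\mathrm{ct}}}
\newcommand{\tsb}{\ct^{\mathrm{sb}}}\newcommand{\wh}{\widehat}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Autoequivalences of the homotopy category of spectra]{The homotopy category of spectra has a strongly unique enhancement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every exact autoequivalence of the homotopy category of all spectra is isomorphic to a suspension. Equivalently, this category has a strongly unique enhancement: every triangle equivalence in Schwede's Rigidity Theorem is induced by an equivalence of models. The main ingredient is a computation of the cohomology of the category of homology theories with coefficients in the phantom maps.
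\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A triangulated category $\ct$ can determine its higher categorical model in two senses. One may ask:
\begin{enumerate}
\item[(a)] Are any two enhancements of $\ct$ equivalent?
\item[(b)] Is every triangle equivalence between the homotopy categories of two such enhancements induced by an equivalence of the enhancements?
\end{enumerate}
Positive answers are known as \emph{uniqueness} and \emph{strong uniqueness} of the enhancement.

The classical example is the bounded derived category of a smooth projective variety, where both answers are positive by Orlov \cite{Or} and Lunts--Orlov \cite{LO}. One starts from an ample sequence, whose mapping spaces are discrete, and propagates a natural isomorphism by induction on the length of a complex.

Now let $\ct=\Ho(\Sp)$ be the homotopy category of spectra. Here (a) is Schwede's Rigidity Theorem \cite{Sch}, which leaves (b) open: it does not exclude exotic autoequivalences of $\Ho(\Sp)$. Canonaco, Neeman and Stellari \cite{CNS} extended (a) to most of the natural subcategories of $\Ho(\Sp)$. They also studied the comparison map from the automorphisms of an enhancement to the exact autoequivalences. The cases in which they know it to be bijective concern perfect complexes on proper schemes \cite[Section~7.3]{CNS}.

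For spectra both halves of Orlov's method are missing. The mapping spaces between finite spectra are far from discrete. More seriously, a general spectrum is reached from finite ones only by homotopy colimits, and these determine morphisms only up to phantom maps. Christensen and Strickland \cite{CS} showed that $\Ho(\Sp)$ is a square-zero extension of the category $\ce$ of homology theories by the bimodule $\Ph$ of phantom maps. Any derivation of $\ce$ with values in $\Ph$ therefore gives an autoequivalence which is invisible on finite spectra and on homology theories.

\subsection*{The results}

We answer (b) in the positive, with no restriction on the spectra involved.

\begin{thmInt}\label{A}
Every exact autoequivalence of $\Ho(\Sp)$ is isomorphic, as an exact functor, to $\Sph^n\wedge-$ for a unique $n\in\ZZ$.
\end{thmInt}

\begin{corInt}\label{B}
The category $\Ho(\Sp)$ has a strongly unique enhancement in the sense of \cite[Section~3.4]{CNS}. For any stable model category $\mathcal C$, every triangle equivalence $\Ho(\Sp)\to\Ho(\mathcal C)$ is isomorphic to the derived functor of a Quillen equivalence. The natural maps
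\[
\ZZ=\Aut_\infty(\Sp)\longrightarrow\Aut\big(\Ho(\Sp)\big)\longrightarrow\Aut\big(\Ho(\Sp)^c\big)
\]
are isomorphisms.
\end{corInt}

The passage from finite spectra to all spectra rests on the following statement. Here $H^*$ is the Hochschild--Mitchell cohomology of a small category, and $\HH^*(\ce,-)$ is the pro-group formed by the cohomology groups of the small full subcategories of $\ce$.

\begin{thmInt}\label{C}
We have $\HH^n\big(\ce,\Hom(\Sigma-,-)\big)=0$ for all $n\geq1$. For all $n\geq0$ there is an isomorphism
\[
H^{n+1}\big(\Ho(\Sp)^c,[\Sigma-,-]\big)\cong\HH^n(\ce,\Ph),
\]
and both sides vanish for $n=0,1$.
\end{thmInt}

There are three steps in the proof of the first assertion. Every spectrum is a sequential homotopy colimit of objects of the subcategory $\tsb$ studied in \cite{CNS}. A counting argument on a tree shows that every class of positive degree comes from the maps which factor through a coproduct of such objects. Postnikov towers then move the class into the maps which factor through cotorsion modules. Finally, the cohomology with these last coefficients is reduced to a vanishing statement about finite spectra.

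The only special property of the sphere that we need, beyond finiteness of the stable stems, is the theorem of Lin and Margolis \cite{Lin,Mar} that $[H\mathbb F_p,\Sph]_*=0$. It plays the role that the vanishing of maps to very negative line bundles plays in \cite{Or}. Several other ideas are borrowed from module theory. Forcing endomorphisms to be scalars by attaching independent pieces, and predicting endomorphisms along the branches of a tree, go back to Corner and Shelah (see \cite{CG}); the tree modules of \cite{Sar} are close to those used here. Section~\ref{ss:ct} adapts standard facts on $\Sigma$-cotorsion modules \cite{GH}, and Lemma~\ref{uniform} uses a trick of Sierpi\'nski \cite{Sie}.

\subsection*{Structure of the paper}

Section~\ref{s1} collects preliminaries, and Section~\ref{s2} deals with finite spectra. The first of the three steps above is in Section~\ref{s3}, and the other two are in Section~\ref{s4}. The main results are proved in Section~\ref{s5}.

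\subsection*{Notation}

From now on $\ct=\Ho(\Sp)$, with morphism groups $[X,Y]$. We write $\mathbf F$ for the $\infty$-category of finite spectra and $\cf$ for a skeleton of $\ct^c$. It has countably many objects and finitely generated morphism groups. We put $\Pi_n(V,V')=[\Sigma^nV,V']$ and $\wh\Pi_n=\Pi_n\otimes\wh\ZZ$. The truncation $\tau_{\leq m}$ kills the homotopy groups above degree $m$, and $X$ is \emph{bounded above} if $X=\tau_{\leq m}X$ for some $m$. The category $\tsb$ consists of the spectra which can be built with cells, in any number, in a finite range of dimensions. Finally $X^{(\Lambda)}$ is a coproduct of copies of $X$.

\section{Preliminaries on phantom maps and cohomology}\label{s1}

This section recalls the structure of $\ct$ modulo phantom maps and sets up the cohomological language.

\subsection{Reminder on phantom maps}

A \emph{module} is an additive functor $\cf\op\to\mathrm{Ab}$. A spectrum $X$ gives the module $hX=[-,X]|_\cf$, and $\Sigma$ extends to an autoequivalence of the category of modules. A map $f$ is \emph{phantom} if $hf=0$. Let $\ce$ be the category of flat modules.

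\begin{reminder}\label{adams}
The following facts are due to Adams, Neeman \cite{Nee} and Christensen--Strickland \cite{CS}.
\begin{enumerate}[(i)]
\item The functor $h$ induces an equivalence $\ct/\Ph\simeq\ce$, and the composite of two phantom maps is zero.
\item Every $X\in\ct$ lies in a triangle $P_1\to P_0\to X\xrightarrow{\partial}\Sigma P_1$, where $\partial$ is phantom and $P_0,P_1$ are summands of coproducts of finite spectra. Hence flat modules have projective dimension at most one, every phantom map out of $X$ factors through $\partial$, and $\Ph(X,Y)\cong\Ext^1(\Sigma hX,hY)$ naturally.
\end{enumerate}
\end{reminder}

For $X\in\ce$ the category of elements $\cf/X$ is filtered. So $X$ has a functorial simplicial projective resolution, with flat syzygies, given by
\begin{equation}\label{bar}
B_nX=\bigoplus_{V_0\to\cdots\to V_n}hV_0\otimes\ZZ[X(V_n)].
\end{equation}

For $V\in\cf$ let $\wh V\in\tsb$ be the smash product of $V$ with the Moore spectrum of $\wh\ZZ$. Then $[\wh V,\wh V']=[V,\wh V']=[V,V']\otimes\wh\ZZ$. The module $h\wh V$ is injective, since it is the character module of the flat left module $\Hom(hV,\QQ/\ZZ)$.

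\subsection{Consequences of the Lin--Margolis theorem}

\begin{lemma}\label{lin}
Every map from a bounded above spectrum $B$ to an object $A\in\tsb$ factors through the rationalization $B_\QQ$.
\end{lemma}

\begin{proof}
The fibre of $B\to B_\QQ$ lies in the localizing subcategory generated by the $H\mathbb F_p$. It therefore suffices to show that the function spectrum $F(H\mathbb F_p,\Sph^{(\Lambda)})$ vanishes, and this can be checked modulo $p$. Choosing a basis of $\mathbb F_p^\Lambda$ exhibits $\prod_\Lambda\Sph/p$ as a coproduct of copies of $\Sph/p$. So $(\Sph/p)^{(\Lambda)}$ is a summand of this product, and the claim follows from $F(H\mathbb F_p,\Sph)=0$ \cite{Lin,Mar}.
\end{proof}

For $N\geq0$, build $\tau_{\leq N}\Sph$ from $\Sph$ by attaching finitely many cells in each dimension $\geq N+2$. Let $E_{N,k}$ be its $k$-skeleton, where $k\geq0$.

\begin{cor}\label{far}
Let $V,V'\in\cf$ and $N\geq0$. Then $\lim_k[E_{N,k}\wedge V,\wh V']=0$. For every integer $r\geq1$, the image of $[E_{N,k}\wedge V,V']\to[V,V']$ lies in $r[V,V']$ for $k\gg0$.
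\end{cor}

\begin{proof}
An element of the limit comes from a map $\tau_{\leq N}\Sph\wedge V\to\wh V'$. This factors through a rational spectrum, and so is zero. The second assertion follows because the terms of the tower are compact groups.
\end{proof}

\subsection{Cohomology of categories}

For a small category $\ca$ and a bifunctor $N\colon\ca\op\times\ca\to\mathrm{Ab}$, let $H^*(\ca,N)$ be the cohomology of the complex
\[
C^n(\ca,N)=\prod_{a_0\to\cdots\to a_n}N(a_0,a_n)
\]
with the Hochschild differential $\delta$, see \cite{BW}. It is $\Ext^*$ from the bifunctor $\ZZ[\ca(-,-)]$ to $N$. For an $\infty$-category we take this as the definition, using chains on the mapping spaces. If $P,R\colon\ca\to\mathrm{Ab}$ are functors and $P$ has free values, then \cite{JP}
\begin{equation}\label{JP}
H^*\big(\ca,\Hom(P,R)\big)=\Ext^*(P,R),
\end{equation}
and similarly over $\QQ$.

A class or cocycle $c$ on $\ca$ restricts along a diagram $X\colon I\to\ca$ to a class or cocycle $c_X$ on $I$ with coefficients $N(X,X)$. For a morphism of diagrams $f\colon X\to Y$, restriction to $I\times[1]$ gives a cochain $k_f$ with coefficients $N(X,Y)$ such that
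\begin{equation}\label{prism}
f\,c_X-c_Y\,f=\delta k_f.
\end{equation}
In particular, if $X$ is a summand of $Y$ then the $(X,X)$-entry of $c_Y$ is cohomologous to $c_X$.

For a large category $\ca$, let $\HH^n(\ca,N)$ be the pro-group $\{H^n(\cb,N)\}$, where $\cb$ runs over the small full subcategories. Its vanishing means that for each $\cb$ the restriction from some $\cb'\supset\cb$ is zero. We only use finite diagram chases with these pro-groups, so the size of the indexing class causes no difficulty.

\begin{lemma}\label{poset}
A localization of small $\infty$-categories $I\to\ca$ induces isomorphisms $H^*(\ca,N)\to H^*(I,N)$. Every small $\ca$ is a localization of a poset $I$ which admits a strictly increasing map $\ell\colon I\to\NN$.
\end{lemma}

\begin{proof}
Restriction of $\mathbf D(\ZZ)$-valued functors from $\ca$ to $I$ is fully faithful. Hence the derived left Kan extension of the diagonal bifunctor of $I$ is that of $\ca$, and the first assertion follows by adjunction. By \cite[Tags 02MD, 02ME]{Ker}, every small $\infty$-category is a localization of a poset, and the last vertex map from a subdivision is a localization. So subdivide once more and let $\ell$ be the dimension.
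\end{proof}

A \emph{test poset} is a poset with such a map $\ell$ and with a least element. We can always adjoin a least element and send it to $0$. Thus, to prove $\HH^n(\ce,N)=0$, it suffices to find for each diagram $X$ on a test poset a small $\cb$ such that $c_X=0$ for all $c\in H^n(\cb,N)$.

The next criterion will be applied twice. We write $Y_{ij}\colon Y_i\to Y_j$ for the structure maps of a diagram.

\begin{lemma}\label{scalar}
Let $N$ be a biadditive bifunctor on an additive category, and let $X$ be a diagram on a poset $I$ with a least element. Suppose that all $X_i$ are summands of an object $G$, and put $Y=X\oplus G\oplus G$. Let $b$ be a cocycle of positive degree on $I$ with coefficients $N(Y,Y)$. Assume that
\begin{equation}\label{sc}
b(\sigma)\,y\in Y_{ij}\,y\,N(G,G)
\end{equation}
for all simplices $\sigma=(i\leq\cdots\leq j)$ and all $y\colon G\to Y_i$. Then the $(X,X)$-entry of $b$ is a coboundary.
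\end{lemma}

\begin{proof}
Let $e_1,e_2\colon G\to Y$ be the inclusions, and let $w(\sigma)$ be the $(e_1,e_1)$-entry of $b(\sigma)$. If $y$ has zero $e_1$-component, then applying \eqref{sc} to $y$, $e_1$ and $y+e_1$ gives $b(\sigma)y=Y_{ij}yw(\sigma)$. Taking $y=e_2$ and $y=e_2f$ shows that $w(\sigma)$ lies in the subgroup $Z\subset N(G,G)$ of elements commuting with every $f\colon G\to G$.

Compression to the summands $X_i$ defines a map from the constant system $Z$ to the system $N(X_i,X_j)$, $i\leq j$. It carries the cocycle $w$ to the $(X,X)$-entry of $b$. As $I$ is contractible, $w$ is a coboundary.
\end{proof}

\section{Finite spectra}\label{s2}

In this section we prove a vanishing theorem for $\mathbf F$ and deduce that $\ct^c$ has no exotic exact autoequivalences.

\subsection{A vanishing theorem}

Fix a poset $J$ and a localization $J\to\mathbf F$.

\begin{prop}\label{finvan}
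We have $H^p(J,\wh\Pi_n)=H^p(\mathbf F,\wh\Pi_n)=0$ for $p\geq1$ and $n\geq0$.
\end{prop}

\begin{proof}
By compactness, $H^p(J,\wh\Pi_n)$ is the limit of the groups $H^p(I,\Pi_n/r)$ over the finite $I\subset J$ and the integers $r\geq1$. So let $c\in H^p(\mathbf F,\Pi_n/r)$, and let $X\colon I\to\mathbf F$ be a diagram on a finite poset with a least element. It suffices to show that $c_X=0$.

Put $G=\bigoplus X_i$ and $Y=X\oplus G\oplus G$. List maps $y_a\colon G\to Y_{i_a}$, $1\leq a\leq s$, which represent all elements of all the groups $[G,Y_i]/r$. Let $F_a$ be the diagram with value $G$ at $j\geq i_a$ and $0$ elsewhere, so that $y_a$ defines a morphism $F_a\to Y$. For $j\geq i_a$ let $C_{a,j}$ be the cofibre of $G=F_a(j)\to Y_j$. The groups involved are finitely generated, so there is an integer $r'$ with the following property:
\begin{enumerate}
\item[$(*)$] If the image of $x\in[\Sigma^nG,Y_j]$ in $[\Sigma^nG,C_{a,j}]$ is divisible by $r'$, then modulo $r$ we have $x\in Y_{i_aj}\,y_a[\Sigma^nG,G]$.
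\end{enumerate}

We choose $E_a=E_{N_a,k_a}$ by induction. Put $Z^0=Y$, and let $Z^a$ be the pushout of $Z^{a-1}\leftarrow F_a\to E_a\wedge F_a$. Let $C'_{a,j}$ be the cofibre of $G\to Z^{a-1}_j$; it is also the cofibre of $E_a\wedge G\to Z^a_j$. First take $N_a$ so large that attaching the cells of $(E_a/\Sph)\wedge G$ affects neither $[\Sigma^nG,-]$ nor $[\Sigma^nE_{a'}\wedge G,-]$ for $a'<a$. Then use Corollary~\ref{far} to choose $k_a$ so that the image of
\[
[\Sigma^nE_a\wedge G,C'_{a,j}]\longrightarrow[\Sigma^nG,C'_{a,j}]=[\Sigma^nG,C_{a,j}]
\]
is divisible by $r'$, for all $j\geq i_a$.

Let $\iota\colon Y\to Z=Z^s$ be the inclusion. It identifies $\Pi_n(Y,Y)$ with $\Pi_n(Y,Z)$. Define a cocycle $b$ by $\iota b=c_Z\iota$; by \eqref{prism} it is cohomologous to $c_Y$. Let $\sigma$ run from $i_a$ to $j$, and represent $c_Z(\sigma)$ by a map $u\colon\Sigma^nZ_{i_a}\to Z_j$. Then $u\circ\Sigma^n(\iota y_a)$ extends over $\Sigma^nE_a\wedge G$, and the extension lifts to $Z^a_j$. Projecting to $C'_{a,j}$ and using $(*)$, we obtain \eqref{sc} for $y_a$, and hence for all $y$. Lemma~\ref{scalar} concludes the proof.
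\end{proof}

\begin{cor}\label{H12}
We have $H^1(\cf,\Pi_1)=H^2(\cf,\Pi_1)=0$.
\end{cor}

\begin{proof}
The group $H^2$ classifies linear extensions of a category, and $H^1$ classifies splittings of the trivial extension \cite{BW}. Splittings and their isomorphisms descend along the ordinary localization $J\to\cf$. So $H^p(\cf,\wh\Pi_1)$ injects into $H^p(J,\wh\Pi_1)=0$ for $p=1,2$.

It remains to see that $H^0$ and $H^1$ vanish with coefficients
\[
\wh\Pi_1/\Pi_1=\prod_k\Hom_\QQ\big(\pi_k\otimes\QQ,\ \pi_{k+1}\otimes\wh\ZZ/\ZZ\big).
\]
By \eqref{JP} these are $\Hom$ and $\Ext^1$ groups of functors from $\cf$ to $\QQ$-vector spaces. The first vanish by Yoneda's lemma, as $\pi_1\Sph$ is torsion. The second vanish because $\pi_k\otimes\QQ$ is projective among additive functors, and these are closed under extensions.
\end{proof}

\subsection{Autoequivalences of the compact objects}

\begin{prop}\label{finite}
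Every exact autoequivalence $\fF$ of $\ct^c$ is isomorphic, as an exact functor, to some $\Sph^n\wedge-$.
\end{prop}

\begin{proof}
Let $V=\fF(\Sph)$, with dual $DV$. Then $DV\wedge V$ is connective, so each $H_*(V;\mathbb F_p)$ is concentrated in one degree. Since $[V,V]=\ZZ$, it follows that $V$ is a sphere. After a shift we may assume that $\fF(\Sph)=\Sph$.

Consider the exact functor $\wh\fF\colon V\mapsto\wh{\fF V}$, with structure isomorphism $\xi\colon\wh\fF\Sigma\to\Sigma\wh\fF$. We lift $J\to\ct^c\xrightarrow{\wh\fF}\ct$ to $\Sp$ by induction over the skeleta of the nerve of $J$. The successive obstructions lie in the groups $H^{n+2}(J,\pi_n\mathrm{Map}(\wh\fF-,\wh\fF-))$, $n\geq1$, see \cite{DKS}. The coefficients are isomorphic to $\wh\Pi_n$, so a lift exists by Proposition~\ref{finvan}. It descends along the localization to a functor $\fG\colon\mathbf F\to\Sp$ inducing $\wh\fF$.

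We claim that the canonical map $z\colon\Sigma\fG V\to\fG\Sigma V$ is inverse to $\xi$. Take a cofibre sequence $V\xrightarrow{f}V'\xrightarrow{g}C\xrightarrow{d}\Sigma V$, and the cofibre sequence $\fG V\to\fG V'\xrightarrow{g'}C'\xrightarrow{d'}\Sigma\fG V$ of $\fG f$. The canonical map $w\colon C'\to\fG C$ satisfies $wg'=\fG g$ and $(\fG d)w=zd'$. Since $\wh\fF$ is exact, there is also a map $w_0$ with $w_0g'=\fG g$ and $\xi(\fG d)w_0=d'$. Then $w-w_0=vd'$ for some $v$, and so
\[
\xi z-1=\xi(\fG d)v+v'\,\Sigma\fG f
\]
for some $v'$. Now take for $f$ the map $V\to E_{N,k}\wedge V$. For $N\gg0$ it is injective on $[V,-]$, so the first term on the right vanishes. By Corollary~\ref{far} the second is divisible by any given $r$ when $k\gg0$. This proves the claim.

Thus $\fG$ preserves $0$ and suspensions, and hence is exact \cite[Section~1.4.2]{HA}. Therefore $\fG\simeq-\wedge\fG(\Sph)$. We obtain an isomorphism of exact functors $\lambda_V\colon\wh V\to\wh{\fF V}$ with $\lambda_\Sph=1$. By naturality $\lambda_V$ carries $\pi_*V$ into $\pi_*\fF V$, so its image in
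\[
[V,\fF V]\otimes\wh\ZZ/\ZZ=\Hom\big(\pi_*V,\ \pi_*\fF V\otimes\wh\ZZ/\ZZ\big)
\]
is zero. Hence $\lambda_V\in[V,\fF V]$, and it is invertible because $\wh\ZZ$ is faithfully flat.
\end{proof}

\section{Working modulo coproducts of objects of $\tsb$}\label{s3}

From now on we work with modules, and put $M(X,Y)=\Hom(\Sigma X,Y)$. In this section we define a subfunctor $\Msb\subset M$ and show that the quotient has no higher cohomology on $\ce$.

\subsection{The subfunctor $\Msb$}

Let $\cf_m\subset\cf$ consist of the finite spectra with cells in dimensions $[-m,m]$. For a module $Y$, let $L_mY$ be the additive left Kan extension of $Y|_{\cf_m}$. The functors $L_m$ commute with coproducts and form a sequence with colimit the identity. We have $L_mY(V)=Y(V)$ for $V\in\cf_m$. Define
\[
\Msb(X,Y)=\mathrm{im}\Big(M\big(X,\textstyle\bigoplus_mL_mY\big)\longrightarrow M(X,Y)\Big).
\]

\begin{lemma}\label{window}
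Let $Y\in\ce$.
\begin{enumerate}[\upshape(i)]
\item The map $L_mY\to L_{m+1}Y$ factors through $hA$ for some $A\in\tsb$.
\item Let $u\in M(X,Y)$. Suppose that there are maps $u_m\colon\Sigma X\to L_mY$, for $m\geq m_0$, such that every element $x$ satisfies $u_m(x)=u(x)$ for $m\gg0$. Then $u\in\Msb(X,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $Y=hW$. Give $\tau_{\geq-m}W$ a cell structure beginning in dimension $-m$, and let $A$ be its $(m+1)$-skeleton. Then $L_mhA=L_mY$. Also $L_{m+1}hA=hA$, since $A$ is a filtered union of objects of $\cf_{m+1}$.

(ii) With $u_{m_0-1}=0$, the differences $u_m-u_{m-1}$ define a map to $\bigoplus L_mY$ which lifts $u$.
\end{proof}

\subsection{The tree construction}

Let $Y\colon I\to\ce$ be a diagram on a test poset. Let $(p_a)_{a\in A}$ be a family of endomorphisms of $Y$ which is \emph{locally finite}: each element is killed by almost all $p_a$. For $B\subset A$ put $p_B=\sum_{a\in B}p_a$. We build an extension of a large coproduct of copies of $Y$ which remembers the $p_a$.

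\begin{construction}\label{tree}
For $m\geq1$ and $i\in I$, use Lemma~\ref{window}(i) to factor the canonical map as
\[
L_{m+\ell(i)}Y_i\longrightarrow D_m(i)\longrightarrow L_{m+\ell(i)+1}Y_i
\]
with $D_m(i)$ flat. For $i<j$, the composites through $L_{m+\ell(j)}Y_j$ make $D_m$ a diagram in $\ce$, with a morphism $L_mY\to D_m$. Every element of $Y$ belongs to $L_mY$ for $m\gg0$. So we get a morphism of diagrams
\[
e\colon Y\longrightarrow\textstyle\prod_mD_m\big/\bigoplus_mD_m.
\]

Let $\kappa$ be an infinite cardinal bounding the sizes of $I$, $A$ and all $D_m(i)$. Let $\lambda>\kappa$ be a strong limit cardinal of cofinality $\omega$, so that $\lambda^{\aleph_0}=2^\lambda$. A \emph{node} is a nonempty finite sequence in $\lambda$. A \emph{branch} is an element of the set $\Lambda$ of infinite sequences, and $\beta|m$ is the initial segment of length $m$ of a branch $\beta$. Put
\[
D=\bigoplus_{m\geq1}D_m^{(\lambda^m)}\ \subset\ \overline D=\prod_{m\geq1}D_m^{(\lambda^m)},
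\]
so that coordinates are indexed by nodes. For a branch $\beta$, placing $D_m$ at the node $\beta|m$ defines a morphism $j_\beta\colon\prod D_m/\bigoplus D_m\to\overline D/D$.

There are $2^\lambda$ functions $S$ which assign to each node a subset of $\lambda$ of size $\leq\kappa$. List them as $(S_\eta)_{\eta\in\Lambda}$, with each function occurring $2^\lambda$ times. For $\alpha\in\lambda$, let $\alpha\eta$ be the branch obtained by putting $\alpha$ in front of $\eta$. Hajnal's free set theorem \cite{Haj} says that, for any map $f$ from $\lambda$ to its subsets of size $\leq\kappa$, there is a subset of size $\lambda$ whose distinct elements $\alpha,\alpha'$ satisfy $\alpha\notin f(\alpha')$. So for each $\eta$ we can choose distinct elements $\alpha_{\eta,a}\in\lambda$, $a\in A$, such that the branches $\beta_{\eta,a}=\alpha_{\eta,a}\eta$ satisfy
\begin{equation}\label{free}
\alpha_{\eta,a}\notin S_\eta(\beta_{\eta,a'}|m)\qquad\text{for all $m$ and all $a\neq a'$.}
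\end{equation}

Let $W=Y^{(\Lambda)}$, and map the $\eta$-th summand to $\overline D/D$ by $\theta_\eta=\sum_aj_{\beta_{\eta,a}}\,e\,p_a$. Finally put $Z=W\times_{\overline D/D}\overline D$. The exact sequence
\[
0\longrightarrow D\longrightarrow Z\xrightarrow{\ q\ }W\longrightarrow0
\]
shows that $Z$ is a diagram in $\ce$.
\end{construction}

\begin{lemma}\label{key}
Let $c$ be a cocycle with coefficients $M/\Msb$, defined on a full subcategory containing the values of $Y$, $W$ and $Z$. Then $c_Y$ is cohomologous to a cocycle $b$ with the following property. If $B\subset A$, and $g\colon G\to Y_i$ is a map in $\ce$ with $p_ag=0$ for all $a\in B$, then $p_B\,b(\sigma)\,g=0$ for every simplex $\sigma=(i\leq\cdots\leq j)$.
\end{lemma}

\begin{proof}
By \eqref{prism} we have $qc_Z-c_Wq=\delta k$. Represent each $c_Z(\sigma)$ by a map $u_\sigma\colon\Sigma Z_i\to Z_j$, and represent the values of $c_W$ and $k$ by maps as well. The equation then holds up to error terms, each of which we lift to $\bigoplus_mL_mW_j=(\bigoplus_mL_mY_j)^{(\Lambda)}$.

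Consider the maps $qu_\sigma$, the representatives of the values of $k$, and the lifted errors. There are at most $\kappa$ of them, and $D$ has size $\leq\lambda$. Hence for all $\eta$ outside a set $\Lambda_0$ of size $\leq\lambda$, their $\eta$-components vanish on $\Sigma D$ and so factor through $\Sigma W$. Restricting to the $\eta$-th summand gives an $(\eta,\eta)$-entry for each of them. Let $b_\eta(\sigma)\in M(Y_i,Y_j)$ be this entry of $qu_\sigma$. The equation shows that, modulo $\Msb$, the cochain $b_\eta$ differs by a coboundary from the $(\eta,\eta)$-entry of $c_W$. So it is a cocycle cohomologous to $c_Y$.

For a node $t$, apply all the $u_\sigma$ to the summand of $\Sigma D$ at $t$. Let $S(t)$ be the set of first terms of the nodes at which one of the resulting elements has a nonzero $\overline D$-coordinate. Elements of $\overline D$ have countable support, so $|S(t)|\leq\kappa$. Choose $\eta\notin\Lambda_0$ with $S_\eta=S$, and put $b=b_\eta$.

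Now fix $B$, $g$ and $\sigma$. Define $\pi\colon Z_j\to\prod_mD_m(j)$ by
\[
\pi(w,z)_m=\sum_{a\in B}z_{\beta_{\eta,a}|m}.
\]
The branches $\beta_{\zeta,a'}$ are pairwise distinct, and each shares its first term with at most one $\beta_{\eta,a}$. Since $z\equiv\sum_\zeta\theta_\zeta w_\zeta$ modulo $D$, and this sum involves finitely many branches, we get
\begin{equation}\label{pi}
\pi(w,z)\equiv e\,p_B\,w_\eta\pmod{\textstyle\bigoplus_mD_m(j)}.
\end{equation}

Let $G'$ be the module of pairs $(x,z)\in G\times\overline D_i$ such that $z$ represents $\theta_\eta gx$ and is supported on the nodes $\beta_{\eta,a'}|m$ with $a'\notin B$. The hypothesis on $g$ makes $G'\to G$ surjective. Its kernel is the part of $D_i$ supported on these nodes. Map $G'$ to $Z_i$ by putting $gx$ in the $\eta$-th summand. By \eqref{free} and the definition of $S$, the composite
\[
\Sigma G'\longrightarrow\Sigma Z_i\xrightarrow{\ u_\sigma\ }Z_j\xrightarrow{\ \pi\ }\textstyle\prod_mD_m(j)
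\]
vanishes on that kernel, so it factors through $\Sigma G$. By \eqref{pi} the resulting map lifts $e\,p_B\,b(\sigma)\,\Sigma g$. After composing with the maps $D_m(j)\to L_{m+\ell(j)+1}Y_j$, Lemma~\ref{window}(ii) shows that $p_B\,b(\sigma)\,\Sigma g$ lies in $\Msb$.
\end{proof}

\begin{prop}\label{step1}
We have $\HH^n(\ce,M/\Msb)=0$ for $n\geq1$.
\end{prop}

\begin{proof}
Let $X\colon I\to\ce$ be a diagram on a test poset. Put $G=\bigoplus X_i$ and $Y=X\oplus G\oplus G$. Let $A$ be the set of pairs $a=(i,y)$ with $y\colon G\to Y_i$. As before, let $F_a$ be the diagram with value $G$ at $j\geq i$ and $0$ elsewhere. The maps $y$ define a morphism $\mathrm{ev}\colon\bigoplus_aF_a\to Y$.

On $Y'=Y\oplus\bigoplus_aF_a$ consider the locally finite family consisting of the projections $p_a$ onto the $F_a$, the projection $p_0$ onto $Y$, and $p_1=p_0-\mathrm{ev}$. Construction~\ref{tree} gives a small subcategory $\cb$, which we enlarge to contain the values of $X$ and $Y$. For any $n$-cocycle $c$ on $\cb$, Lemma~\ref{key} gives a cocycle $b$ cohomologous to $c_{Y'}$.

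Fix $a=(i,y)$ and $\sigma=(i\leq\cdots\leq j)$, and let $g_a\colon G=F_a(i)\to Y'_i$ be the inclusion. We apply the lemma three times.
\begin{itemize}
\item With $g=g_a$ and $B=\{0\}\cup A\setminus\{a\}$, we get $b(\sigma)g_a=Y'_{ij}g_aw$ for some $w\in(M/\Msb)(G,G)$.
\item With $g=y$ and $B=A$, we get $b(\sigma)y=p_0b(\sigma)y$.
\item With $g=y+g_a$ and $B=\{1\}$, we then get $p_0b(\sigma)y=Y_{ij}yw$.
\end{itemize}
So the $(Y,Y)$-entry of $b$ satisfies \eqref{sc}, and $c_X$ is a coboundary by Lemma~\ref{scalar}.
\end{proof}

\section{Maps which factor through cotorsion modules}\label{s4}

We now introduce a second subfunctor $\Mct\subset M$. We show that classes coming from $\Msb$ also come from $\Mct$, and that $\Mct$ has no cohomology at all.

\subsection{Cotorsion modules and small ideals}\label{ss:ct}

A module $T$ is \emph{cotorsion} if $\Ext^1(X,T)=0$ for all $X\in\ce$. Since $\cf$ is countable, every flat module is a transfinite extension of countable flat modules, and these have the form $\colim hV_k$ for a sequence $V_0\to V_1\to\cdots$ in $\cf$. By Eklof's lemma \cite{GT}, $T$ is therefore cotorsion if and only if $\lim^1T(V_k)=0$ for all such sequences.

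It follows that cotorsion modules are closed under quotients and extensions. Every module of the form $\prod_{k\in\NN}N_k/\bigoplus N_k$ is cotorsion: in the $k$-th coordinate, solve the first $k$ equations of the $\lim^1$ problem. So is $hR$ for a rational spectrum $R$, which receives no nonzero phantom maps.

We say that $T$ is \emph{stationary} if all the towers $T(V_k)$ satisfy the Mittag-Leffler condition. Stationary modules are cotorsion. Conversely, a countable cotorsion module is stationary, because a tower of countable groups with $\lim^1=0$ is Mittag-Leffler \cite{Gr}.

Let $\Mct(X,Y)\subset M(X,Y)$ consist of the maps which factor through a cotorsion module. It is the directed union of the groups $M(X,T)$ over the cotorsion submodules $T\subset Y$. In particular, \emph{$\Mct(-,Y)$ is exact on short exact sequences of flat modules}.

For a stationary $T$, let $\langle T\rangle$ be the smallest class containing $T$ and closed under coproducts, products and quotients. These operations preserve the index at which the images in a tower stabilize, so all members of $\langle T\rangle$ are stationary. Let $\cd_T$ be the ideal of the morphisms $v$ in $\cf$ such that $hv$ factors through a member of $\langle T\rangle$. We call these ideals \emph{small}. They form a directed set, and each submodule $\cd_T(-,V)\subset hV$ belongs to $\langle T\rangle$.

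\begin{lemma}\label{small}
\begin{enumerate}[\upshape(i)]
\item A map to $\bigoplus_bhV_b$ factors through a cotorsion module if and only if its image lies in $\bigoplus_b\cd(-,V_b)$ for some small ideal $\cd$.
\item Every element of a small ideal $\cd$ has finite order.
\item Let $v\colon V\to V'$. Suppose that $vg=0$ for every $g\colon U\to V$ in $\cf$ with $\cd(V,-)g=0$. Then $v\in\cd$.
\item Given $\cd$, $V$ and $N$, the map $\cd(E_{N,k}\wedge V,-)\to\cd(V,-)$ is zero for $k\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The ``if'' part is clear. Conversely, let $T_0\subset\bigoplus hV_b$ be cotorsion, with projections $T_b\subset hV_b$. It suffices to show that $\bigoplus T_b$ is stationary, and this can be tested on countable sets of indices. The projection of $T_0$ to a countable subsum is countable and cotorsion, hence stationary, and the corresponding $T_b$ are its quotients.

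(ii) Write $\cd=\cd_T$, and let $T'\in\langle T\rangle$ and $U\in\cf$. The sequence $U\xrightarrow{2}U\xrightarrow{3}\cdots$ shows that $rT'(U)$ is divisible for some $r\geq1$. Hence any map $T'\to h\wh V'$ lands in the torsion submodule, which is that of $hV'$.

(iii) The map $hv$ vanishes on the kernel of $hV\to T'=\prod\cd(-,V'')$, where the product runs over all elements $V\to V''$ of $\cd$. As $h\wh V'$ is injective, $hv$ extends to a map $T'\to h\wh V'$. This lands in $hV'$ by the proof of (ii).

(iv) The images of $T(E_{N,k}\wedge V)\to T(V)$ are constant for $k\geq k_0$. The same $k_0$ works for every $T'=\cd(-,V')$. Since $T'$ is stationary, the constant image is the image of $\lim_kT'(E_{N,k}\wedge V)$, which is zero by Corollary~\ref{far}.
\end{proof}

\begin{lemma}\label{acyclic}
For every small ideal $\cd$ and every free abelian group $A$ we have $H^*\big(\cf,\cd(\Sigma-,-)\otimes A\big)=0$.
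\end{lemma}

\begin{proof}
The nerve of $\cf$ is a countable increasing union of finite subcomplexes. By the Milnor sequence, it suffices to find for each finite subcomplex $K$ a larger one $K'$ such that restriction from $K'$ to $K$ is zero on cohomology.

For each $N$, use Lemma~\ref{small}(iv) to choose $E_N=E_{N,k}$ so that $\iota_N\colon\Sph\to E_N$ induces the zero map $\cd(\Sigma E_N\wedge V,-)\to\cd(\Sigma V,-)$ for all vertices $V$ of $K$. We claim that for $N\gg0$ the maps
\begin{equation}\label{iota}
\iota_N\colon\cd(\Sigma V,V')\longrightarrow\cd(\Sigma V,E_N\wedge V')
\end{equation}
are bijective for all vertices $V,V'$. For $N\gg0$ we have $[\Sigma V,V']=[\Sigma V,E_N\wedge V']$, and by Lemma~\ref{small}(ii) the right-hand side of \eqref{iota} lies in its finite torsion subgroup. If $\iota_Nv\in\cd$ for infinitely many $N$, then $v$ satisfies the hypothesis of Lemma~\ref{small}(iii), since $\iota_N$ is eventually injective on each $[U,V']$. The claim follows.

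Fix such an $N$, and let $K'$ contain the image of the homotopy $K\times\Delta^1\to\cf$ given by $\iota_N$. For a cocycle $c$ on $K'$, formula \eqref{prism} on $K$ reads $\iota_Nc=\delta k$. By \eqref{iota}, $c|_K$ is a coboundary.
\end{proof}

\subsection{From $\Msb$ to $\Mct$}

\begin{prop}\label{step2}
For all $n$, the map $\HH^n(\ce,\Msb)\to\HH^n(\ce,M)$ factors through $\HH^n(\ce,\Mct)$.
\end{prop}

\begin{proof}
The truncations commute with filtered colimits of spectra. Hence they preserve phantom maps and act on $\ce$. Put $\Theta X=\prod_{k\geq0}\tau_{\leq k}X$, with its natural map $\iota\colon X\to\Theta X$. As $X\to\tau_{\leq m}X$ is an isomorphism on $\cf_m$, the map $L_m\iota$ has a natural retraction.

Let $N(X,Y)=M(X,\bigoplus L_mY)$, and let $N'(X,Y)$ be the image of $N(\Theta X,Y)\to N(X,Y)$. For a cocycle $c$ with coefficients $N/N'$ and a diagram $X$, we have $c_{\Theta X}\iota=0$ by definition of $N'$. So $\iota c_X$ is a coboundary by \eqref{prism}, and the retractions show that $c_X$ is one too. Thus $\HH^*(\ce,N/N')=0$.

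The telescope of the sequence $L_m$ gives an exact sequence
\[
0\longrightarrow N\xrightarrow{1-\mathrm{shift}}N\longrightarrow\Msb\longrightarrow0.
\]
Consequently $N'/(1-\mathrm{shift})N'\to\Msb$ is an isomorphism on $\HH^*$. It remains to show that $N'\to M$ takes values in $\Mct$.

By Lemma~\ref{window}(i), it suffices to prove that the image of any map $u\colon\Sigma\Theta X\to\bigoplus_mhA_m$, with $A_m\in\tsb$, lies in a cotorsion submodule. By Lemma~\ref{lin}, each component $\Sigma\tau_{\leq k}X\to hA_m$ factors through a map $hR_{k,m}\to hA_m$ with $R_{k,m}$ rational. The sum $T$ of the images of these maps is a quotient of $h(\bigoplus R_{k,m})$, and so is cotorsion. The module $(T+\mathrm{im}\,u)/T$ is a quotient of $\prod_k\Sigma\tau_{\leq k}X/\bigoplus_k\Sigma\tau_{\leq k}X$. Hence $T+\mathrm{im}\,u$ is cotorsion.
\end{proof}

\subsection{Two tools}

Lemma~\ref{acyclic} treats one small ideal at a time. The values of a cocycle with coefficients $\Mct$ need not lie in a single small ideal, and the next two lemmas deal with this difficulty.

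Suppose that a biadditive bifunctor $N$ is a directed union of subfunctors $N_\cd$. A family of cochains $(k_l)$ on $I$ is \emph{uniform} if, for each simplex $\sigma$, there is one $\cd$ such that all $k_l(\sigma)$ lie in $N_\cd$.

\begin{lemma}\label{uniform}
Let $N=\bigcup N_\cd$ be as above, on an additive category with countable coproducts. Suppose given countably many $I$-diagrams $A^\nu$ and countably many morphisms $f_l\colon A^{\nu(l)}\to A^{\nu'(l)}$. Then there is a small full subcategory $\cb$ with the following property. For every cocycle $c$ on $\cb$ there are cocycles $c^\nu$, cohomologous to $c_{A^\nu}$, and a uniform family $(k_l)$ with
\[
f_l\,c^{\nu(l)}-c^{\nu'(l)}f_l=\delta k_l.
\]
\end{lemma}

\begin{proof}
Put $A=\bigoplus A^\nu$, and regard the $f_l$, $l\in\NN$, as endomorphisms of $A$. On $A^{(\NN)}$ consider the shift $s$, its left inverse $t$, and $f=\bigoplus_lf_l$. With $i$ and $p$ the inclusion of and the projection onto the first summand, we have $f_l=p\,t^lf\,s^l\,i$.

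Apply \eqref{prism} to the five morphisms $i,p,s,t,f$. For a composite $gg'$, formula \eqref{prism} holds with the cochain $gk_{g'}+k_gg'$. Hence $f_lc_A-c_Af_l=\delta k_l$, where all $k_l(\sigma)$ lie in the subfunctor generated by five elements. Let $c^\nu$ be the diagonal entries of $c_A$, and take the appropriate entries of these equations.
\end{proof}

Fix an integer $d\geq1$. Let $P$ be the finite poset of nonempty subsets of $\{0,\dots,d\}$, ordered by reverse inclusion. Let $Q$ be the countable poset of pairs $q=(S,t)$, where $S\in P$ and $t\colon S\to\cf$ is a functor on the ordered set $S$. The order is given by $q\leq q|_{S'}$ for $S'\subset S$. We write $Q_S$ for the fibre over $S$, and put $V_q=t(\min S)$ and $V^q=t(\max S)$. Then $V_q$ is covariant and $V^q$ is contravariant in $q$.

\begin{lemma}\label{cube}
Let $n<d$. For a cosimplicial abelian group $C$ we have $\lim^n_{S\in P\op}C^S\cong H^n(C)$. For a bifunctor $N$ on $\cf$, pulled back along $q\mapsto V_q$, we have $H^n(Q,N)\cong H^n(\cf,N)$.
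\end{lemma}

\begin{proof}
By cofinality \cite[Lemma~1.2.4.17]{HA}, the derived limit is the $d$-th partial totalization of $C$. This gives the first assertion. The same derived limit is computed by the cellular complex $n\mapsto\prod_{|S|=n+1}C^S$.

For $C=C^*(\cf,N)$, this is the normalized cochain complex of the following category $\cf'$. Its objects are the pairs $(V,k)$ with $0\leq k\leq d$, and its non-identity morphisms $(V,k)\to(V',k')$ are the maps $V\to V'$, for $k<k'$. The poset $Q$ is the subdivision of $\cf'$, so the first vertex map $Q\to\cf'$ is a localization \cite[Tag 02ME]{Ker}. Now apply Lemma~\ref{poset}.
\end{proof}

\subsection{The cohomology of $\Mct$}

Let $\cz$ be the category of free abelian groups and $\cs=\mathrm{Fun}(Q,\cz)$. We regard objects of $\cz$ as constant functors. Define a functor $\cs\times P\to\ce$ by
\[
(A,S)\longmapsto R_SA=\bigoplus_{q\in Q_S}hV_q\otimes A_q.
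\]
For $S\supset S'$ put $K_{S,S'}(A,A')=\Mct(R_SA,R_{S'}A')$. The \emph{$q$-th column} of an element is its restriction to the summand indexed by $q\in Q_S$. By Lemma~\ref{small}(i), $K_{S,S'}$ is a directed union of subfunctors indexed by the small ideals. A family of columns defines an element of $K_{S,S'}$ exactly when all their entries lie in one small ideal. Let $K^\Delta_{S,S'}\subset K_{S,S'}$ be the direct summand in which the $q$-th column lands in the summand indexed by $q'=q|_{S'}$, for every $q$.

\begin{lemma}\label{diag}
Inclusion and restriction induce isomorphisms
\[
\HH^*(\cs,K_{S,S'})\longleftarrow\HH^*(\cs,K^\Delta_{S,S'})\longrightarrow\HH^*(\cz,K^\Delta_{S,S'}).
\]
\end{lemma}

\begin{proof}
We omit the subscripts. Let $\rho\colon\HH^*(\cs,K)\to\HH^*(\cz,K^\Delta)$ be restriction followed by projection. For $A\in\cs$ put $\bar A=\bigoplus_{q\in Q}A_q\in\cz$, with inclusions $i_q$ and projections $p_q$. For a cochain $\gamma$ on $\cz$ with coefficients $K^\Delta$, define a cochain $\mu\gamma$ on $\cs$ as follows. The $q$-th column of $(\mu\gamma)_A$ is the $q$-th column of $\gamma_{\bar A}$, precomposed with $i_q$ and postcomposed with $\bar A\xrightarrow{p_q}A_q\to A_{q'}$. This is a map of complexes with values in the direct summand $K^\Delta$. It therefore suffices to show that $\mu\colon\HH^*(\cz,K^\Delta)\to\HH^*(\cs,K)$ is inverse to $\rho$.

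Let $A$ be a diagram in $\cz$ and $\gamma$ a cocycle. Apply Lemma~\ref{uniform} to the morphisms $i_q\colon A\to\bar A$. After changing $\gamma_A$ and $\gamma_{\bar A}$ by coboundaries, the differences $\gamma_A-p_q\gamma_{\bar A}i_q$ are the coboundaries of a uniform family. Take the $q$-th column of the $q$-th member of this family. By uniformity these columns assemble to a cochain with coefficients $K^\Delta$, which shows that $\rho\mu=1$.

Now let $A$ be a diagram in $\cs$ and $c$ a cocycle. For $q\in Q_S$, let $F_q$ be the diagram in $\cs$ with value $\bar A$ on the elements $\geq q$ and $0$ elsewhere. Apply Lemma~\ref{uniform} to the morphisms
\[
\bar A\longleftarrow F_q\longrightarrow A
\]
which at $q$ are the identity and $p_q$. The only element of $Q_{S'}$ above $q$ is $q'$. So the $q$-th column of $c^{F_q}$ has a single entry $x_q$. Up to coboundaries of uniform families, the left-hand morphisms identify $x_q$ with the $(q',q)$-entry of $c^{\bar A}$. In the same sense, the right-hand morphisms identify the $q$-th column of $c^A$ with $x_q$, precomposed with $i_q$ and postcomposed with $\bar A\to A_{q'}$. Assembling the columns gives $\mu\rho=1$.
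\end{proof}

\begin{prop}\label{step3}
We have $\HH^n(\ce,\Mct)=0$ for all $n\geq0$.
\end{prop}

\begin{proof}
Choose $d>n$. The cohomology of $\cs\times P$ with coefficients $\Mct(R-,R-)$ is the hypercohomology of $\cs$ with coefficients in the complex
\[
K^\bullet(A,A')=C^\bullet\big(P,\Mct(RA,RA')\big).
\]
Each term is a finite product of bifunctors $K_{S,S'}$, and the $K^\Delta_{S,S'}$ form a subcomplex $K^{\Delta,\bullet}$. By Lemma~\ref{diag} we have $\HH^n(\cs,K^\bullet)\cong\HH^n(\cz,K^{\Delta,\bullet})$. For $A,A'\in\cz$,
\[
K^{\Delta,\bullet}(A,A')=\colim_{\cd}\ \Hom\Big(A,\ C^\bullet\big(Q,\cd(\Sigma-,-)\otimes A'\big)\Big).
\]
This complex is exact in degrees $<d$ by Lemmas~\ref{acyclic} and~\ref{cube}. Hence $\HH^n\big(\cs\times P,\Mct(R-,R-)\big)=0$.

Let $X\colon I\to\ce$ be a diagram, and define $A\colon I\to\cs$ by $A_q=\ZZ[X(V^q)]$. Then $R_SA$ is the value at $S$ of the simplicial resolution \eqref{bar} of $X$. Let $\varepsilon\colon RA\to X$ be the augmentation, a morphism of diagrams on $I\times P$. By the above, every $n$-cocycle $c$ on a sufficiently large subcategory of $\ce$ restricts to a coboundary on $RA$. So $c_X\varepsilon$ is a coboundary by \eqref{prism}. On the other hand, the exactness of $\Mct(-,X_j)$ and Lemma~\ref{cube} show that
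\[
\varepsilon^*\colon H^n\big(I,\Mct(X,X)\big)\longrightarrow H^n\big(I\times P,\Mct(RA,X)\big)
\]
is an isomorphism. Hence $c_X$ is a coboundary.
\end{proof}

\section{Proofs of the main results}\label{s5}

We now assemble the pieces, first for phantom maps and then for autoequivalences.

\subsection{Cohomology with coefficients in the phantom maps}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $n\geq1$. The map $\HH^n(\ce,\Msb)\to\HH^n(\ce,M)$ is an epimorphism by Proposition~\ref{step1}. It is zero by Propositions~\ref{step2} and~\ref{step3}. So $\HH^n(\ce,M)=0$.

Let $\cb\subset\ce$ be a small full subcategory containing $h\cf$, and consider the complex of bifunctors
\[
M(B_kX,Y)=\prod_{V_0\to\cdots\to V_k}\Hom\big(\ZZ[X(V_k)],\ Y(\Sigma V_0)\big),\qquad k\geq0.
\]
The functor $X\mapsto\ZZ[X(V_k)]$ is projective on $\cb$. By \eqref{JP} and Yoneda's lemma, the $k$-th term has cohomology $C^k(\cf,\Pi_1)$ in degree zero and none in higher degrees. So the hypercohomology of the complex is $H^*(\cf,\Pi_1)$. By Reminder~\ref{adams}, its cohomology bifunctors are $M$ in degree $0$ and $\Ph$ in degree $1$. We obtain exact sequences
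\[
\HH^{n+1}(\ce,M)\longrightarrow H^{n+1}(\cf,\Pi_1)\longrightarrow\HH^n(\ce,\Ph)\longrightarrow\HH^{n+2}(\ce,M),
\]
whose outer terms vanish for $n\geq0$. The last assertion is Corollary~\ref{H12}.
\end{proof}

\subsection{Autoequivalences and strong uniqueness}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\fF$ be an exact autoequivalence of $\ct$, with structure isomorphism $\xi\colon\fF\Sigma\to\Sigma\fF$. It preserves $\ct^c$. By Proposition~\ref{finite}, after a shift its restriction to $\ct^c$ is isomorphic to the identity as an exact functor. We then have natural isomorphisms $hX\cong h\fF X$, and we lift them to isomorphisms $X\cong\fF X$. Conjugating by these, we may assume that $\fF$ is the identity on objects, and that the maps
\[
D(f)=\fF f-f\qquad\text{and}\qquad\xi_X-1
\]
are all phantom. As phantom maps compose to zero, $D$ is an additive derivation.

We show that $D$ vanishes on phantom maps. Take a triangle $P_1\xrightarrow{f}P_0\xrightarrow{g}X\xrightarrow{\partial}\Sigma P_1$ as in Reminder~\ref{adams}. There are no nonzero phantom maps out of $P_0$, $P_1$ or $\Sigma P_1$, so $(f,g,\fF\partial)$ is also distinguished. Hence there is a map $w\colon X\to X$ with $wg=g$ and $(\fF\partial)w=\partial$. Both $w-1$ and $\fF\partial$ are phantom, so $\fF\partial=\partial$. Any phantom map out of $X$ has the form $v\partial$, and $\fF v=v$. Thus $D$ is a $1$-cocycle on $\ct/\Ph\simeq\ce$ with coefficients $\Ph$.

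Since $\HH^1(\ce,\Ph)=0$, on every small full subcategory there are phantom maps $\varphi_X\colon X\to X$ with
\begin{equation}\label{inner}
D(f)=f\varphi_X-\varphi_Yf\qquad\text{for all }f\colon X\to Y.
\end{equation}
Since $\HH^0(\ce,\Ph)=0$, each $X$ lies in a small subcategory $\cb_X$ such that all solutions on $\cb_X$ have the same value $\varphi_X$ at $X$. A solution on $\cb_X\cup\cb_Y$ shows that these values satisfy \eqref{inner} on all of $\ct$. Then $1-\varphi$ is a natural isomorphism from the identity to $\fF$.

Conjugating by it, we may assume that $\fF$ is the identity functor. Now $\Sigma^{-1}(\xi-1)$ is a natural phantom endomorphism of the identity, and so is zero because $\HH^0(\ce,\Ph)=0$. Hence the isomorphism is one of exact functors. The integer $n$ is determined by $\fF(\Sph)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
By Schwede's theorem \cite{Sch}, any stable model category whose homotopy category is triangle equivalent to $\Ho(\Sp)$ is Quillen equivalent to spectra. Likewise any enhancement of $\Ho(\Sp)$ is equivalent to $\Sp$, see \cite[Section~3.3]{CNS}. A given triangle equivalence differs from the one so obtained by an exact autoequivalence of $\Ho(\Sp)$. By Theorem~\ref{A} this is a suspension, which lifts to the model. Finally, an autoequivalence of the $\infty$-category $\Sp$ is the smash product with an invertible spectrum, that is, with a sphere. The last assertion therefore follows from Theorem~\ref{A} and Proposition~\ref{finite}.
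\end{proof}

\end{document}
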